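# Holonomicity, singular support and characteristic cycles of arithmetic $\mathscr D$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Berthelot's conjectures on the stability of holonomicity for all smooth formal schemes. On a smooth variety, we show that Berthelot's characteristic variety is the singular support in Beilinson's sense, which gives a criterion for local acyclicity in $p$-adic cohomology in every dimension. We show that Berthelot's characteristic cycle equals Saito's characteristic cycle of an $\ell$-adic companion. Finally, we prove a Deligne–Laumon theorem in arbitrary relative dimension. Its one-dimensional case settles the situation left open by Lazda.

## 1. Introduction

Let $k$ be a perfect field of characteristic $p$. Let $V$ be a complete discrete valuation ring of mixed characteristic with residue field $k$, with a lift of a power of Frobenius. A *variety* is a quasi-projective $k$-scheme. We write $D(X)$ for the triangulated category of overconvergent arithmetic $\mathscr D$-modules on a variety $X$, as in [AC18, Abe18]. An object is *lisse* if its cohomology objects are overconvergent isocrystals. Precise conventions are in §2.

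### Previous results

Lazda [Laz21, Theorem 9.2] considered an overconvergent $F$-isocrystal $E$ on a relative curve $f:U\to S$ having a smooth compactification with boundary *étale* over $S$. He proved that $f_!E$ is lisse if and only if the Swan conductor at infinity is locally constant. He left open the case of a finite flat boundary, which is the generality of the Deligne–Laumon theorem [Lau81]. For smooth *proper* morphisms, direct images of isocrystals are lisse [Abe19], and Qin [Qin26] has proved the corresponding conjecture of Berthelot for rigid cohomology.

For étale sheaves, the Deligne–Laumon theorem led to a general theory. Local acyclicity is governed by Beilinson's singular support [Bei16], and its failure is measured by Saito's characteristic cycle [Sai17]. On the $p$-adic side, Berthelot [Ber02, §5] defined a characteristic variety $\operatorname{Char}(M)$ and a cycle $\operatorname{CC}(M)$ by Frobenius descent and good filtrations. To my knowledge, the best results about them were the following.

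* Berthelot conjectured [Ber02, 5.3.6] that holonomic $F$-modules are stable under the cohomological operations. This was known for curves [Car06a, CT12] and for *projective* formal schemes [Car11a].
* $\operatorname{Char}(M)$ is equidimensional, and is Lagrangian for log-extendable isocrystals [Car17].
* On *curves*, $\operatorname{CC}(M)$ is given by Swan conductors [AM15].
* Duality commutes with smooth pullback. Abe [Abe14, §3] expected the same for non-characteristic pullback.

### New results

**Theorem A.** *Let $\mathfrak X$ be any smooth formal $V$-scheme and $T$ a divisor of its special fibre, possibly empty. Let $\mathcal E$ be a coherent $F$-$\mathscr D^\dagger_{\mathfrak X}({}^\dagger T)_{\mathbb Q}$-module that is holonomic outside $T$. Then $\mathcal E$ is an overholonomic $\mathscr D^\dagger_{\mathfrak X,\mathbb Q}$-module, and in particular is holonomic.*

Thus holonomic and overholonomic $F$-complexes coincide. They are therefore stable under extraordinary inverse image, proper direct image and local cohomology, which proves the conjectures of [Ber02, 5.3.6].

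To state the next theorem, let $f:X\to S$ be a morphism of varieties. Call $M\in D(X)$ *locally acyclic* over $S$ if, for every closed $Z\subset S$ and every $G\in D(S)$,
$$i_Z^!G=0\quad\Longrightarrow\quad i_{f^{-1}Z}^!(M\otimes f^+G)=0 .$$
Equivalently, $M\otimes f^+(-)$ commutes with direct images along open immersions. Call $M$ *universally locally acyclic* (ULA) if this holds after every base change. For étale sheaves this is a standard reformulation of universal local acyclicity; compare [Sai17, §8].

Let $X$ be smooth and let $\Lambda\subset T^*X$ be closed and conical. A *test pair* is a diagram $X\xleftarrow{h}W\xrightarrow{f}Y$ of smooth varieties. A *relation* at a geometric point $w$ is a pair of covectors $(\xi,\theta)$ at $h(w)$ and $f(w)$ with $h^*\xi=f^*\theta$. The pair is *$\Lambda$-transversal* at $w$ if there is no nonzero relation with $\xi\in\Lambda$. This is an open condition on $w$.

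Following [Bei16], $M$ is *micro-supported* on $\Lambda$ if $h^+M$ is ULA over $Y$ for every $\Lambda$-transversal test pair. We call $h$ transversal if $(h,W\to\operatorname{Spec}k)$ is. In that case $h^\circ\Lambda\subset T^*W$ denotes the closed set of pullbacks of covectors in $\Lambda$.

**Theorem B.** *Let $X$ be a smooth variety and $M\in D(X)$. Then $M$ is micro-supported on $\Lambda$ if and only if $\operatorname{Char}(M)\subset\Lambda$. If $h:W\to X$ is $\operatorname{Char}(M)$-transversal, then*
$$\operatorname{Char}(h^+M)\subset h^\circ\operatorname{Char}(M),\qquad h^!M\simeq h^+M[2\dim W-2\dim X].$$

**Theorem C.** *Let $X$ be a smooth variety and $M\in D(X)$. Let $\mathcal F$ be a constructible étale complex on $X$ with coefficients in a finite field of characteristic $\ell\ne p$. Suppose that*
$$\chi_c(Z,g^+M)=\chi_c(Z_{\bar k},g^*\mathcal F)\quad\text{for every morphism of varieties }g:Z\to X. \tag{1}$$
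*Then Berthelot's cycle $\operatorname{CC}(M)$ equals Saito's cycle $\operatorname{CC}(\mathcal F)$.*

*In particular, let $k$ be finite and let $j:U\to X$ be an open immersion. Let $E$ be an overconvergent $F$-isocrystal on $U$, and let $\bar{\mathcal L}$ be the reduction modulo $\ell$ of a lisse $\ell$-adic companion of $E$. Then $\operatorname{CC}(j_!E)=\operatorname{CC}(j_!\bar{\mathcal L})$. If $j$ is affine, then also $\operatorname{Char}(j_!E)=SS(j_!\bar{\mathcal L})$.*

The next criterion requires no good compactification. Locally on the base, it applies to every smooth affine morphism of pure relative dimension.

**Theorem D.** *Let $S$ be a variety. Let $U\to\mathbb P^n\times S$ be an affine immersion such that $f:U\to S$ is smooth of pure relative dimension $d$. Let $E$ be an overconvergent $F$-isocrystal on $U$. For a closed point $s\in S$ put*
$$\chi_j(s)=(-1)^{d-j}\chi_c(U_s\cap L,E),$$
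*where $L$ is a general linear subspace of codimension $j$. Then $\boldsymbol\chi=(\chi_d,\dots,\chi_0)$ is constructible and lower semicontinuous for the lexicographic order. If $\boldsymbol\chi$ is locally constant, then $f_!E$ is lisse.*

**Corollary E.** *Let $X\to S$ be a smooth projective relative curve and let $Z\subset X$ be a closed subscheme, finite and flat over $S$. Write $j:U\to X$ for its complement and $f:U\to S$ for the projection. Let $E$ be an overconvergent $F$-isocrystal of rank $r$ on $U$. Then*
$$\delta(s)=\sum_{x\in Z(\bar s)}\bigl(r+\operatorname{Sw}_xE_{\bar s}\bigr)$$
*is lower semicontinuous, and it is locally constant if and only if $f_!E$ is lisse. If $S$ is smooth, this is also equivalent to $j_!E$ being ULA over $S$.*

### Methods and scope

Theorem A follows Caro's induction on the support. The difficulty is that the support may be singular. Caro handled this with Noot-Huyghe's comparison theorem, which requires projectivity. We instead project the support finitely onto an affine space and use adjunction twice.

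For Theorem B, the usual proof in characteristic zero does not carry over, because restriction to a subvariety does not commute with raising the level of differential operators. Smooth pullback and proper direct image do commute with it, and these suffice to define the Radon transform. We combine this observation with Beilinson's Radon argument and a Bertini lemma for cubics.

The strategy for Theorem C is that of Saito–Yatagawa [SY17], who compare two étale sheaves. Theorem D is analogous to the complex equisingularity criterion of [Tib98].

The Milnor formula obtained here, Proposition 4.1(d), is summed over a proper fibre. We do not identify its individual terms with the vanishing cycles of [Abe19].

## 2. Conventions and cited results

### 2.1. Formal schemes

Formal schemes are smooth, separated and quasi-compact over $V$. We drop the subscript $\mathbb Q$ from $\mathscr D^\dagger$ and $\mathscr D^\dagger({}^\dagger T)$. The functors $({}^\dagger Z)$ and $\mathbb R\Gamma^\dagger_Z$ are Caro's; see [Car16].

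**(F1)** The sheaf $\mathscr D^\dagger({}^\dagger T)$ is coherent. For divisors $T\subset T'$, the functor $({}^\dagger T')$ on coherent $\mathscr D^\dagger({}^\dagger T)$-modules is a flat extension of scalars. A coherent $\mathscr D^\dagger({}^\dagger T)$-module vanishing outside $T$ is zero [Ber96, §4.3].

**(F2)** For a closed immersion $u$, the functor $u_+$ identifies coherent modules with coherent modules supported on the image. Its inverse is $u^!$, and the same holds with overconvergent singularities. It preserves and reflects holonomicity of $F$-modules. A holonomic $F$-module is $\mathcal O_{\mathbb Q}$-coherent on a dense open set [Ber02, §5.3; Car16].

**(F3)** Let $r$ be proper, and let $T$ and $r^{-1}T$ be divisors. Then $r_+$ takes coherent $\mathscr D^\dagger({}^\dagger r^{-1}T)$-complexes to coherent $\mathscr D^\dagger({}^\dagger T)$-complexes and commutes with Frobenius. If $r$ is also smooth, then $r_+$ is left adjoint to $r^!$ on these categories [Vir04; Car06b, §1.2].

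**(F4)** A coherent $F$-$\mathscr D^\dagger({}^\dagger T)$-module that is $\mathcal O_{\mathbb Q}$-coherent outside $T$ is an $F$-isocrystal overconvergent along $T$ (Berthelot; see [Car06a, 2.2.12] and the conventions of [AM15]). It is therefore overholonomic [CT12, §2.3].

**(F5)** Overholonomicity is a local property. It is stable under cones, direct summands, passage to cohomology modules, extraordinary inverse images, proper direct images, $({}^\dagger Z)$ and $\mathbb R\Gamma^\dagger_Z$. Overholonomic $F$-modules are holonomic [Car09, Car11b].

### 2.2. Varieties

The cohomology modules of an object of $D(X)$ are finite extensions of overholonomic modules admitting a Frobenius structure for some power of Frobenius. *Isocrystal* means an overconvergent isocrystal with the same property. We use the following formalism from [AC18], [Abe18, §1] and [Abe19, §3], which is summarized in [Laz21, §1].

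There are six operations $f^+,f_+,f^!,f_!,\otimes,\mathbb D$, and $\otimes$ has a unit $\mathbf 1$. They satisfy localization, base change, the projection and Künneth formulas, and purity for smooth morphisms and smooth pairs. We omit Tate twists. Stalks $M_x=i_x^+M$ at closed points detect the zero object. Every object is lisse on the strata of some stratification. Dimensions of stalks and Euler characteristics of fibres are taken over the coefficient field of the point.

There are two $t$-structures.

* For the *holonomic* one, objects of the heart are called *modules* and cohomology is written $H^i$. For affine $f$, the functor $f_+$ is right $t$-exact and $f_!$ is left $t$-exact. For an affine immersion both are $t$-exact.
* For the *constructible* one, $f^+$ and $\otimes$ are exact and $f_+$ is left exact. We place isocrystals in its heart.

On a smooth variety of dimension $n$, an isocrystal $E$ is dualizable for $\otimes$, and $E[n]$ is a module. Being lisse descends along alterations [Abe19, Lemma 3.3].

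We freely replace $k$ by a finite extension. This is an étale base change and affects none of our assertions.

### 2.3. Curves

Let $c$ be a rational point of a smooth curve $C$, let $j:C\setminus\{c\}\to C$, and let $E$ be an isocrystal on $C\setminus\{c\}$. Let $h^0(E)$ be the dimension of the space of horizontal sections of $E$ over the Robba ring at $c$. Write $j_*E$ for the constructible $H^0$ of $j_+E$.

**(C1)** The stalk of $j_*E$ at $c$ has dimension $h^0(E)$, and $j_*E[1]$ is the intermediate extension of $E[1]$. We have $h^0(E)\le\operatorname{rk}E$, with equality exactly when $E$ extends to an isocrystal on $C$. The extension is then $j_*E$ [Cre12; AM15; Ked07, §5].

**(C2)** For $G\in D(C)$ and a general closed point $t$, put
$$a_c(G)=\chi(G_t)-\chi(G_c)+\operatorname{Sw}_c(G).$$
The coefficient of $T_c^*C$ in $\operatorname{CC}(G)$ is $-a_c(G)$ [AM15, §§2.3, 4.1].

We also use the $p$-adic local monodromy theorem and the Grothendieck–Ogg–Shafarevich formula [Ked06, §4].

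**Lemma 2.1** (compare [Abe19, §3]). *If $G\in D(S)$ has lisse pullback to every smooth curve, then $G$ is lisse.*

*Proof.* We may assume that $G$ lies in the constructible heart. By Kedlaya's semistable reduction theorem [Ked11] and descent along alterations, we may assume that $S$ is smooth and that $G$ is an isocrystal $E$ outside a strict normal crossings divisor $Z$. We may also assume that $E$ extends logarithmically, with nilpotent residues, to a good compactification.

Restricting to curves transverse to $Z$ shows that the residues along $Z$ vanish. So $E$ extends to an isocrystal $\bar E$ on $S$. By purity, $i_Z^!\bar E$ lies in constructible degrees $\ge2$. Hence the identity of $E$ extends to a morphism $G\to\bar E$.

On a connected smooth curve mapping to $S$ and meeting $S\setminus Z$, this is a generic isomorphism of isocrystals, hence an isomorphism. Such curves pass through every closed point. ∎

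## 3. Proof of Theorem A

**Lemma 3.1.** *Let $\mathfrak S=\widehat{\mathbb A}^d$, with special fibre $S$, and let $r:\mathfrak S\times\widehat{\mathbb P}^N\to\mathfrak S$ be the projection. Let $B\subset S$ be a divisor. Let $Y\subset S\times\mathbb A^N$ be a closed subscheme, finite over $S$ and étale over $S\setminus B$. Let $\mathcal C$ be the category of coherent $\mathscr D^\dagger({}^\dagger r^{-1}B)$-modules supported on $Y$.*

*Then $r_+$ is exact and faithful on $\mathcal C$. If $\mathcal M\in\mathcal C$ and $r_+\mathcal M$ is overholonomic, then $\mathcal M$ is overholonomic.*

*Proof.* Over $\mathfrak S\setminus B$, lift $Y$ to a finite étale cover $\mathfrak Y$, and lift its closed immersion by lifting the coordinate functions. By (F2), over this open set $r_+$ becomes direct image along $\mathfrak Y\to\mathfrak S\setminus B$. That functor is exact and faithful. By (F1) and (F3), $r_+$ is therefore exact and faithful on $\mathcal C$.

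For every divisor $H\supset Y$ we have $({}^\dagger H)\mathcal M=0$ by (F1). Hence $\mathbb R\Gamma_Y^\dagger\mathcal M\simeq\mathcal M$, and the unit $\mathcal M\to r^!r_+\mathcal M$ factors through a morphism
$$\alpha:\mathcal M\longrightarrow\mathcal N:=\mathbb R\Gamma^\dagger_Y\,r^!r_+\mathcal M .$$
Suppose that $r_+\mathcal M$ is overholonomic. Then $\mathcal N$ is overholonomic by (F5). It is unchanged by $({}^\dagger r^{-1}B)$, so its cohomology lies in $\mathcal C$. Over $\mathfrak S\setminus B$ it corresponds to the pullback of $r_+\mathcal M$ to $\mathfrak Y$. So $\mathcal N$ is concentrated in degree zero, by (F1).

By the triangle identity for the adjunction, $r_+\alpha$ is a split monomorphism. Therefore $\alpha$ is injective, and $r_+(\operatorname{coker}\alpha)$ is a direct summand of the overholonomic module $r_+\mathcal N$.

We can thus repeat the construction with $\operatorname{coker}\alpha$ in place of $\mathcal M$. This embeds $\operatorname{coker}\alpha$ in an overholonomic module $\mathcal N'$. Then $\mathcal M=\ker(\mathcal N\to\mathcal N')$ is overholonomic by (F5). ∎

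**Lemma 3.2.** *Let $Y=\operatorname{Spec}R$ be a reduced affine variety of dimension $d\ge1$, and let $h\in R$ be a nonzerodivisor. There is a finite morphism $(g_1,\dots,g_d):Y\to\mathbb A^d$, étale over a dense open set, with $g_1\in hR$.*

*Proof.* Since $\dim R/hR<d$, Noether normalization [Eis95, Theorem 13.3] gives a finite morphism $(\nu_1,\dots,\nu_d)$ with $\nu_1\in hR$.

In the total fraction ring of $R$, choose $d$ elements giving a separating transcendence basis on each $d$-dimensional component. Multiply them by the $p$-th power of $h$ times a common denominator. We obtain $a_1,\dots,a_d\in hR$ whose differentials are generically independent on those components.

Put $g_i=\nu_i^{p^e}+a_i$ with $e\ge1$, so that $dg_i=da_i$. Fix generators of the $k[\nu]$-module $R$, and filter $R$ by degree in $\nu$. Multiplication by $a_i$ raises degree by at most a constant. If $p^e$ exceeds this constant, the relations $\nu_i^{p^e}=g_i-a_i$ show that elements of bounded degree generate $R$ over $k[g]$. So $g$ is finite. Components of dimension $<d$ do not dominate $\mathbb A^d$, so $g$ is étale over a dense open set. ∎

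*Proof of Theorem A.* Let $Y$ be the reduced closure of the support of $\mathcal E|_{\mathfrak X\setminus T}$. By (F1), $\mathcal E$ is supported on $Y$. We use induction on $d=\dim Y$. The question is local, so assume that $\mathfrak X$ is affine and connected and that $T=\{h=0\}$.

If $d\le0$, then $Y\cap T=\emptyset$. By (F2), $\mathcal E$ is a direct image from finitely many points, and so is overholonomic.

Let $d\ge1$. Choose $g$ on $Y$ by Lemma 3.2. Lift it to $g:\mathfrak X\to\mathfrak S=\widehat{\mathbb A}^d$ so that $g_1$ is a multiple of $h$ on the whole special fibre. Choose a divisor $B\subset\mathbb A^d$ containing the first coordinate hyperplane, such that $Y$ is étale over its complement. Then $T_1=g^{-1}B$ is a divisor containing $T$, and $\dim(Y\cap T_1)<d$. Put $\mathcal E_1=({}^\dagger T_1)\mathcal E$.

Extend $g$ to a closed immersion $u:\mathfrak X\to\mathfrak S\times\widehat{\mathbb A}^N$. Since $u(Y)$ is finite over $\mathbb A^d$, it is closed in $\mathbb A^d\times\mathbb P^N$. Thus $u_+\mathcal E_1$ extends by zero to an object $\mathcal M$ of the category $\mathcal C$ of Lemma 3.1, and $\mathcal M$ has a Frobenius structure.

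Over $\mathfrak S\setminus B$, the module $\mathcal M$ corresponds to a holonomic $F$-module on $\mathfrak Y$. After enlarging $B$, this module is $\mathcal O_{\mathbb Q}$-coherent by (F2). Then $r_+\mathcal M$ is a coherent $F$-$\mathscr D^\dagger({}^\dagger B)$-module that is $\mathcal O_{\mathbb Q}$-coherent outside $B$. It is overholonomic by (F4). By Lemma 3.1, so is $\mathcal M$, and hence so is $\mathcal E_1\simeq u^!u_+\mathcal E_1$.

In particular, $\mathcal E_1$ is $\mathscr D^\dagger$-coherent. Since $({}^\dagger T)\mathcal E_1\simeq\mathcal E_1$, it is also $\mathscr D^\dagger({}^\dagger T)$-coherent. The kernel and cokernel of $\mathcal E\to\mathcal E_1$ are therefore coherent $F$-$\mathscr D^\dagger({}^\dagger T)$-modules. They are holonomic outside $T$ and supported on $Y\cap T_1$. By induction they are overholonomic, and hence so is $\mathcal E$. ∎

## 4. The characteristic variety

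We recall the construction of [Ber02, §5].

A good filtration on a coherent $\mathscr D_X^{(0)}$-module $N$ gives a coherent sheaf $\operatorname{gr}N$ on $T^*X$. Consider its support, and its class in the Grothendieck group $G_0(\Lambda)$ for any closed conical $\Lambda$ containing the support. These invariants are independent of the filtration.

By Frobenius descent [Ber00], a coherent $\mathscr D_X^{(m)}$-module is the pullback, under the $m$-th power of absolute Frobenius, of a unique coherent $\mathscr D_X^{(0)}$-module. It is assigned the invariants of that module. A coherent $\widehat{\mathscr D}^{(m)}_{\mathfrak X,\mathbb Q}$-module is assigned the invariants of the reduction of any lattice. In short exact sequences, supports form unions and classes add.

A coherent $\mathscr D^\dagger$-module $M$ has models $M^{(m)}$ for large $m$, related by flat extension of scalars. Any two such systems eventually agree. If $M$ has a structure for the $p^s$-Frobenius, then $F^*M^{(m)}\simeq M^{(m+s)}$ for large $m$. So the invariants of $M^{(m)}$ are constant for sufficiently divisible $m$. The same then holds for extensions of such modules.

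For holonomic $M$, the resulting support $\operatorname{Char}(M)$ has dimension at most $n=\dim X$. The $n$-dimensional cycle of the resulting class is $\operatorname{CC}(M)$.

For $M\in D(X)$ with $X$ smooth, restrict to formal lifts of affine open subsets, forgetting overconvergence, and put
$$\operatorname{Char}(M)=\bigcup_i\operatorname{Char}(H^iM),\qquad \operatorname{CC}(M)=\sum_i(-1)^i\operatorname{CC}(H^iM).$$
These glue, because any two lifts of a smooth affine variety are isomorphic. Forgetting overconvergence is exact and conservative, and commutes with extraordinary inverse image and proper direct image [AC18, §1].

For $f:X\to Y$, consider $T^*X\xleftarrow{df}X\times_YT^*Y\xrightarrow{\mathrm{pr}}T^*Y$, and put $f_\circ\Lambda=\mathrm{pr}(df^{-1}\Lambda)$. The next proposition uses the method of [Lau83] and [Ber02, §5.4].

**Proposition 4.1.** *Let $M\in D(X)$, and let all varieties below be smooth.*

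*(a) $M$ is lisse if and only if $\operatorname{Char}(M)$ lies in the zero section. It vanishes if and only if $\operatorname{Char}(M)$ is empty.*

*(b) If $h$ is smooth, then $\operatorname{Char}(h^+M)=h^\circ\operatorname{Char}(M)$.*

*(c) If $f$ is proper, then $\operatorname{Char}(f_+M)\subset f_\circ\operatorname{Char}(M)$. For a closed immersion, equality holds and multiplicities are preserved.*

*(d) Let $f:X\to C$ be a proper morphism to a curve, with $(\mathrm{id},f)$ transversal to $\operatorname{Char}(M)$ outside a finite set $\Sigma$ of rational points. Then, for every rational point $c$ of $C$,*
$$-a_c(f_+M)=\sum_{x\in\Sigma,\ f(x)=c}(\operatorname{CC}(M),df)_x .$$
*Here $df$ is the section of $T^*X$ given by a local coordinate at $c$.*

*Proof.* Part (a) holds on formal lifts by [Ber02, §5.3]. Being lisse can be checked there by [Laz21, Lemma 1.11].

For the other parts we may assume that $M$ is a module. Factor $f$ as a closed immersion followed by a projection $\mathbb P^N\times Y\to Y$. Each factor lifts to formal schemes locally on its target, and $h$ lifts locally on its source. The intersection numbers in (d) are unchanged by a closed immersion. So we may assume that the morphisms lift.

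Smooth inverse image and proper direct image preserve coherence at each level. They commute with derived reduction modulo a uniformizer and with Frobenius descent. After inverting $p$, they also commute with raising the level [Ber00, §3; Ber02, §§3.4–3.5, 4.3].

We use the following observation. Let $t$ be a central nonzerodivisor and $N$ a bounded coherent complex whose derived reduction modulo $t$ has characteristic variety in $\Lambda$. Then the modules $(H^iN/t\text{-torsion})/t$ have characteristic variety in $\Lambda$, and the alternating sum of their classes is the class of the derived reduction. Indeed, $H^iN/t$ embeds in the cohomology of the derived reduction. If $A\subset H^iN$ is the torsion submodule, then $A/t\subset H^iN/t$. So $A$ is a finite extension of modules with characteristic variety in $\Lambda$, and its contribution $[A/t]-[A[t]]$ vanishes.

Take $t$ to be a uniformizer, at a sufficiently divisible level. This reduces the computation to a coherent $\mathscr D^{(0)}_X$-module $N$ with a good filtration. For smooth pullbacks and closed immersions, the induced filtrations give the asserted equalities directly.

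For proper $f$, take the direct image of the Rees module of $N$. It is a bounded coherent graded complex over the Rees ring [Lau83]. Setting the Rees parameter equal to $1$ gives $f_+N$. Setting it equal to $0$ gives
$$\mathbb R\mathrm{pr}_*\,\mathbb L(df)^*(\operatorname{gr}N\otimes\omega_{X/Y}).\tag{2}$$
Apply the observation with $t$ the Rees parameter. This proves (c), and shows that the class of $f_+M$ in $G_0(f_\circ\operatorname{Char}M)$ is the class of (2).

In case (d), compute the length of (2) at the generic point of $T^*_cC$. Only the lines $\{x\}\times T_c^*C$ with $x\in\Sigma$ contribute. Since $\operatorname{gr}N$ is graded, the contribution of $x$ is the alternating sum of the lengths of the Tor modules of $\operatorname{gr}N$ with the section $df$ at $x$. By Serre's formula this is $(\operatorname{CC}(M),df)_x$. Now apply (C2). ∎

## 5. Local acyclicity

The ULA objects form a triangulated subcategory. The condition is Zariski local and stable under base change. It has the following further properties.

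**(U1)** *Smooth pullback preserves ULA objects, and reflects them if it is surjective.* Indeed, smooth pullback commutes with $\otimes$ and with $i^!$.

**(U2)** *Proper direct image over the base preserves ULA objects, and direct image by a closed immersion reflects them.* This follows from the projection formula and base change.

**(U3)** *If $M$ is ULA over $S$ and $S\to S'$ is smooth, then $M$ is ULA over $S'$. The converse holds if $S\to S'$ is étale.* The first statement holds because smooth pullback preserves the condition $i^!G=0$. For the converse, $X$ is open in $X\times_{S'}S$.

**(U4)** *Every object is ULA over $\operatorname{Spec}k$.* This is the Künneth formula $(\mathrm{id}\times i)^!(M\boxtimes G)\simeq M\boxtimes i^!G$.

**(U5)** *A lisse object $L$ on a smooth variety is ULA for every smooth morphism.* By (U3) it suffices to treat the identity. Every pullback of $L$ is dualizable. If $i^!G=0$, then for all $A$,
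$$\operatorname{Hom}(i_+A,L\otimes G)=\operatorname{Hom}(i_+A\otimes L^\vee,G)=0.$$

**Lemma 5.1.** *If $G\in D(S)$ is ULA for the identity of $S$, then $G$ is lisse.*

*Proof.* By Lemma 2.1 we may assume that $S$ is a smooth curve and that $G$ is lisse outside one point $c$. Let $G_0$ be the lowest nonzero constructible cohomology object of $G$. Put $E=j^+G_0$ and $r=\operatorname{rk}E$.

For an isocrystal $N$ on a punctured neighbourhood of $c$, local acyclicity gives $G\otimes j_+N\simeq j_+(j^+G\otimes N)$. In the lowest degree this reads
$$G_0\otimes j_*N\simeq j_*(E\otimes N).$$
Taking $N$ trivial gives $G_0\simeq j_*E$. Taking stalks gives
$$\dim (G_0)_c\cdot h^0(N)=h^0(E\otimes N).\tag{3}$$

Equation (3) also holds after any finite cover of the curve, and such a cover does not change $\dim(G_0)_c$. Choose a cover on which $E$ becomes unipotent at a point above $c$. On this cover take for $N$ the logarithmic isocrystal whose monodromy is a single Jordan block of size $r$. Then $h^0(N)=1$ and $h^0(E\otimes N)=r$.

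Hence $\dim(G_0)_c=r$, and $G_0=j_*E$ is lisse by (C1). By (U5), the truncation of $G$ above this degree is again ULA. We conclude by induction on the number of nonzero cohomology objects. ∎

**Lemma 5.2.** *Let $v:X\to X'$ be a closed immersion of smooth varieties, and suppose that $v_+M$ is micro-supported on $\Lambda'$. Let $X\xleftarrow{h}W\xrightarrow{f}Y$ be a test pair and $w\in W$ a closed point. Then $h^+M$ is ULA over $Y$ near $w$ in each of the following cases.*

*(a) $\Lambda'=v_\circ\Lambda$, and $(h,f)$ is $\Lambda$-transversal at $w$.*

*(b) The relations at $w$ form a line spanned by $(\xi,\theta)$, where $\theta\ne0$ and some lift of $\xi$ to $T^*X'$ lies outside $\Lambda'$.*

*Proof.* By (U3) we may assume that $Y=\mathbb A^e$. Take an étale neighbourhood $X''$ of $x=h(w)$ in $X'$ with an étale map $(\rho,z):X''\to X\times\mathbb A^c$, where $\rho$ is a retraction and $X=\{z=0\}$. This identifies $T_x^*X'$ with $T_x^*X\oplus k^c$.

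Put $\widetilde W=X''\times_XW$, with its map $\tilde h$ to $X'$. Then $\tilde h^+v_+M$ is the direct image of $h^+M$ under $W\subset\widetilde W$.

For $b_1,\dots,b_c\in k^e$, extend $f$ by $\tilde f=f\circ\mathrm{pr}_W+\sum z_ib_i$. The relations of $(\tilde h,\tilde f)$ at $w$ are the pairs $((\xi,b(\theta)),\theta)$, where $(\xi,\theta)$ is a relation of $(h,f)$ and $b(\theta)=(\theta(b_i))_i$.

In case (a), $(\tilde h,\tilde f)$ is $\Lambda'$-transversal at $w$ for every $b$. In case (b), it is transversal once $b$ is chosen so that $(\xi,b(\theta))$ is the given lift. Now apply (U2). ∎

## 6. Proof of Theorem B

### 6.1. The Radon transform

Let $P$ be a projective space of dimension $n\ge2$ and $P'$ its dual. Let $Q\subset P\times P'$ be the incidence variety, with projections $\pi$ and $\pi'$. At $z\in Q$, the relations of $(\pi,\pi')$ form a line spanned by a pair $(\xi_z,\theta_z)$ of nonzero covectors. This identifies $Q$ with both $\mathbb P(T^*P)$ and $\mathbb P(T^*P')$.

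For closed $Z\subset Q$, let $Z_P\subset T^*P$ and $Z_{P'}\subset T^*P'$ be the corresponding cones, together with the zero sections. The pair $(\pi,\pi')$ is $Z_P$-transversal exactly outside $Z$.

Put $R=\pi'_+\pi^+$ and $R'=\pi_+\pi'^+$. There is a distinguished triangle
$$L\to R'RM\to M[2-2n]\to\qquad\text{with $L$ constant.}\tag{4}$$
This is Radon inversion [Bei16, §1.6], and the usual proof applies here. The kernel of $R'R$ is the direct image of $\mathbf 1$ under $Q\times_{P'}Q\to P\times P$. The fibres of this map are linear subspaces of $P'$, of dimension $n-1$ over the diagonal and $n-2$ elsewhere. Restricting cohomology classes from $P'$ exhibits the kernel as an extension of $\mathbf 1_{\mathrm{diag}}[2-2n]$ by a constant complex.

The next lemma is Beilinson's argument [Bei16, §3], carried out with (U1)–(U5).

**Lemma 6.1.** *Suppose that $\pi^+M$ is ULA over $P'$ outside a closed set $Z\subset Q$. Then $RM$ is micro-supported on $Z_{P'}$, and $M$ is micro-supported on $Z_P$.*

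*Proof.* Let $P'\xleftarrow hW\xrightarrow fY$ be $Z_{P'}$-transversal. Since $Z_{P'}$ contains the zero section, $f$ is smooth. Put $Q_W=Q\times_{P'}W$. By proper base change and (U2), it suffices to show that the pullback of $M$ to $Q_W$ is ULA over $Y$.

Outside the preimage of $Z$, it is ULA over $W$, hence over $Y$ by (U3).

At a point $(z,w)$ with $z\in Z$, we claim that $Q_W\to P\times Y$ is smooth. Suppose that a covector $(\xi,\eta)$ pulls back to zero. Then there is a covector $\theta$ on $P'$ with $\pi^*\xi=\pi'^*\theta$ and $f^*\eta=-h^*\theta$. The first equation makes $\theta$ a multiple of $\theta_z$, so $\theta\in Z_{P'}$. Transversality gives $\theta=0$ and $\eta=0$, and then $\xi=0$. This proves the claim, and (U4) and (U1) give the ULA property near $(z,w)$.

So $RM$ is micro-supported on $Z_{P'}$. It follows that $\pi'^+RM$ is ULA over $P$ outside $Z$. Exchanging $P$ and $P'$, we find that $R'RM$ is micro-supported on $Z_P$. By (4) and (U5), so is $M$. ∎

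**Proposition 6.2.** *Let $M\in D(P)$. Let $Z\subset Q$ be the projectivization of $\operatorname{Char}(M)$, and put $\Delta=\pi'(Z)$.*

*(a) $RM$ is lisse exactly outside $\Delta$.*

*(b) $M$ is micro-supported on $(\pi'^{-1}\Delta)_P$.*

*(c) If $H\in P'$ and $\pi^+M$ is ULA over $P'$ near $\pi'^{-1}(H)$, then $H\notin\Delta$.*

*Proof.* Let $Z'\subset Q$ be the projectivization of $\operatorname{Char}(RM)$. Proposition 4.1(b),(c) gives $Z'\subset Z$. The same estimate for $R'$, together with (4), gives $Z\subset Z'$. Now (a) follows from Proposition 4.1(a).

By (a) and (U5), $\pi'^+RM$ is ULA over $P$ outside $\pi'^{-1}\Delta$. Lemma 6.1, with $P$ and $P'$ exchanged, and (4) give (b).

In case (c), properness and (U2) show that $RM$ is ULA for the identity near $H$. Apply Lemma 5.1 and (a). ∎

### 6.2. Isolating a covector

**Lemma 6.3.** *Let $\Lambda\subset T^*P$ be closed and conical, of dimension at most $n$. Let $\xi\ne0$ be a covector at a rational point $x$. After a finite extension of $k$, there is a cubic form $\phi$ with $\phi(x)=0$ and $d\phi(x)=\xi$, such that $d\phi(y)$ is nonzero and lies outside $\Lambda$ at every other zero $y$ of $\phi$.*

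*Proof.* Add the zero section to $\Lambda$. Let $A$ be the affine space of cubics with the prescribed $1$-jet at $x$, in a fixed trivialization of $\mathcal O(3)$. Cubics separate $1$-jets at two distinct points. So evaluation from $(P\setminus\{x\})\times A$ to the bundle of $1$-jets over $P\setminus\{x\}$ is smooth and surjective.

That bundle has dimension $2n+1$. The jets with value $0$ and derivative in $\Lambda$ form a subset of dimension at most $n$. Its preimage therefore has dimension less than $\dim A$, and does not dominate $A$. ∎

Let $\iota:P\to\widetilde P$ be the cubic Veronese embedding. Denote the objects of §6.1 for $\widetilde P$ with tildes. For $M\in D(P)$ put $\widetilde M=\iota_+M$.

Given $(x,\xi)$, apply Lemma 6.3 to $\operatorname{Char}(M)$. Let $H\subset\widetilde P$ be the hyperplane corresponding to $\phi$, and put $\tilde z=(x,H)\in\widetilde Q$. Since $\operatorname{Char}(\widetilde M)=\iota_\circ\operatorname{Char}(M)$, we obtain:

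**(∗)** *No point of $\tilde\pi'^{-1}(H)$ other than $\tilde z$ lies in the projectivization of $\operatorname{Char}(\widetilde M)$. The point $\tilde z$ lies in it if and only if $\xi\in\operatorname{Char}(M)$.*

### 6.3. $M$ is micro-supported on $\operatorname{Char}(M)$

First let $X=P$. Let $z\in Q$ be a closed point with $\xi_z\notin\operatorname{Char}(M)$, and choose $H$ as above for $\xi=\xi_z$. By (∗), $H\notin\widetilde\Delta$.

By Proposition 6.2(b), $\widetilde M$ is micro-supported on a cone that does not contain the conormal covector of $H$ at $x$. This covector is a lift of $\xi_z$. Lemma 5.2(b), applied to the pair $(\pi,\pi')$, shows that $\pi^+M$ is ULA over $P'$ near $z$.

By Lemma 6.1, $M$ is therefore micro-supported on the union of $\operatorname{Char}(M)$ and the zero section. The zero section can be omitted. Where the fibre of $\operatorname{Char}(M)$ is nonempty it already contains $0$, and near any other point $M$ vanishes.

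For general $X$ the assertion is local. Choose a closed immersion $v:X\to\mathbb A^n\subset P$ and an extension $\overline M\in D(P)$ of $v_+M$. The case just proved shows that $v_+M$ is micro-supported on $v_\circ\operatorname{Char}(M)$. Apply Lemma 5.2(a).

### 6.4. Minimality

Suppose that $M$ is micro-supported on $\Lambda$, and let $\xi\notin\Lambda$ be a covector at a closed point $x$. We show that $\xi\notin\operatorname{Char}(M)$.

If $\xi=0$, then $\Lambda$ is empty over a neighbourhood of $x$. There $M$ is ULA for the constant map to $0\in\mathbb A^1$. Let $j:\mathbb G_m\to\mathbb A^1$, and take $G=j_+\mathbf 1$ in the definition of local acyclicity. We get $M\otimes(j_+\mathbf 1)_0=0$. This stalk is nonzero by (C1), so $M=0$ near $x$.

Let $\xi\ne0$. Choose $v$ and $\overline M$ as in §6.3, and lift $\xi$ to $\bar\xi\in T_x^*P$. Apply §6.2 to $\overline M$ and $\bar\xi$. By (∗) and §6.3, $\tilde\pi^+\widetilde M$ is ULA over $\widetilde P'$ near every point of $\tilde\pi'^{-1}(H)$ other than $\tilde z$.

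To treat $\tilde z$, consider the test pair
$$X\longleftarrow X\times_{\widetilde P}\widetilde Q\longrightarrow\widetilde P' .$$
Its middle term is a smooth hypersurface in $X\times\widetilde P'$. So its relations at $\tilde z$ form a line, spanned by a pair with first entry $d\phi(x)|_X=\xi$. The test pair is thus $\Lambda$-transversal at $\tilde z$. By the hypothesis and (U2), $\tilde\pi^+\widetilde M$ is ULA near $\tilde z$ as well.

Proposition 6.2(c) gives $H\notin\widetilde\Delta$. By (∗), $\bar\xi\notin\operatorname{Char}(\overline M)$. Hence $\xi\notin\operatorname{Char}(M)$.

### 6.5. Transversal pullback

Put $\Lambda=\operatorname{Char}(M)$, and let $h$ be $\Lambda$-transversal. If $(h',f)$ is $h^\circ\Lambda$-transversal, then $(hh',f)$ is $\Lambda$-transversal. So $h^+M$ is micro-supported on $h^\circ\Lambda$, and §6.4 gives the inclusion in Theorem B.

For the isomorphism, factor $h$ through its graph. Smooth purity and Proposition 4.1(b) reduce us to a closed immersion of codimension $c$. Let $j$ be the complementary open immersion.

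Locally, $W=f^{-1}(0)$ for a smooth $f:X\to\mathbb A^c$, and $(\mathrm{id},f)$ is $\Lambda$-transversal along $W$. So $M$ is ULA over $\mathbb A^c$ near $W$. With smooth base change, this gives $h^!(M\otimes j_+\mathbf 1)=0$.

Tensor the triangle $h_+\mathbf 1[-2c]\to\mathbf 1\to j_+\mathbf 1\to$ with $M$ and apply $h^!$. We obtain $h^+M[-2c]\simeq h^!M$. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

By base change, condition (1) is preserved under pullback and under direct image with compact support.

**Lemma 7.1** (compare [SY17, §3]). *If $G$ and $\mathcal G$ satisfy (1) on a smooth connected curve $C$, then $a_c(G)=a_c(\mathcal G)$ at every rational point $c$.*

*Proof.* Taking $Z$ to be a point in (1) shows that the stalks have equal Euler characteristics. It remains to compare Swan conductors.

Let $\bar C$ be the smooth compactification, and let $C^\circ\subset C\setminus\{c\}$ be a dense open set on which both objects are lisse. At each point $x\ne c$ of $\bar C\setminus C^\circ$, choose a finite separable extension $L_x$ of the local field over which both Swan conductors vanish. For $G$ this is possible by the local monodromy theorem.

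Let $N$ be a common multiple of the degrees of the $L_x$. By weak approximation and Krasner's lemma, there is a generically étale cover of $\bar C$ of degree $N$ that is split at $c$ and is given by copies of $L_x$ at each $x$. Let $Z$ be the preimage of $C^\circ$. The Grothendieck–Ogg–Shafarevich formula gives
$$\chi_c(Z,G)=\chi(G_t)\chi_c(Z)-N\operatorname{Sw}_c(G),$$
and the same holds for $\mathcal G$. Now use (1). ∎

*Proof of Theorem C.* Both cycles are local and compatible with closed immersions. Embedding an affine open subset of $X$ in projective space and extending by zero, we may assume that $X=P$ has dimension $n\ge2$.

Let $\Lambda$ be the union of $\operatorname{Char}(M)$, $SS(\mathcal F)$ and the zero section. It has dimension $n$ by [Bei16]. In both cycles, the coefficient of the zero section is $(-1)^n$ times the Euler characteristic of a general stalk. These coefficients agree by (1).

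Let $\Lambda_1$ be another $n$-dimensional component of $\Lambda$, with coefficients $m$ in $\operatorname{CC}(M)$ and $m'$ in $\operatorname{CC}(\mathcal F)$. Choose $(x,\xi)\in\Lambda_1$ lying on no other component, and choose $\phi$ by Lemma 6.3.

Over $\{\phi\ne0\}$, the map $(y,\psi)\mapsto d(\psi/\phi)(y)$, with $\psi$ a cubic form, is a surjection of vector bundles onto the cotangent bundle. The preimage of $\Lambda$ has codimension at least $n$. We can therefore choose $\psi$ with $\psi(x)\ne0$ such that $d(\psi/\phi)(y)\in\Lambda$ for only finitely many $y$.

Consider the pencil
$$P\xleftarrow{\ h\ }W=\{(y,t)\in P\times C:\phi(y)=t\psi(y)\}\xrightarrow{\ f\ }C,$$
where $C\subset\mathbb A^1$ is a neighbourhood of $0$ over which $f$ is smooth. Near $(x,0)$, the map $h$ is an open immersion and $f=\phi/\psi$.

At a point $(y,0)$, the relations are spanned by $(d\phi(y),\psi(y)\,dt)$. So $(h,f)$ is $\Lambda$-transversal there unless $y=x$. By the choice of $\psi$, the point $(x,0)$ is isolated in the non-transversal locus. Since $f$ is proper, after shrinking $C$ it is the only point of that locus.

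By Theorem B, $(\mathrm{id},f)$ is transversal to $\operatorname{Char}(h^+M)$ away from this point. Put $\mu=(\Lambda_1,df)_x$, which is positive. Proposition 4.1(d) gives
$$-a_0(f_+h^+M)=m\mu .$$
Saito's Milnor formula [Sai17, Theorem 5.9] says that minus the total dimension of the vanishing cycles at an isolated characteristic point equals the intersection number of $\operatorname{CC}(\mathcal F)$ with $df$. With proper base change, it gives
$$-a_0(Rf_*h^*\mathcal F)=m'\mu .$$
By Lemma 7.1, $m=m'$. This proves the first assertion.

Companions have the same Frobenius polynomials at all closed points, under a fixed identification of coefficient fields. Their pullbacks to any variety therefore have the same $L$-function. By the trace formulas of Grothendieck and of Étesse–Le Stum [ELS93], its degree is minus the compactly supported Euler characteristic in either theory. Reduction modulo $\ell$ preserves Euler characteristics, so (1) holds.

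If $j$ is affine, then $j_!E[\dim X]$ is a module and $j_!\bar{\mathcal L}[\dim X]$ is perverse. The supports of their cycles are then $\operatorname{Char}$ and $SS$, by [Car17] and [Sai17, Proposition 5.14] respectively. ∎

## 8. Proof of Theorem D and Corollary E

For $G$ on a smooth connected curve, a point $c$ and a general point $t$, put $e_c(G)=\chi(G_c)-\chi(G_t)$. This is additive in triangles.

**Lemma 8.1.** *If $G$ is a module, then $e_c(G)\ge0$, with equality exactly when $G$ is lisse at $c$.*

*Proof.* We may assume that $G$ is simple. If $G$ is supported at $c$, then $e_c(G)=\dim G_c>0$. Otherwise $G=j_*E[1]$ near $c$, and $e_c(G)=\operatorname{rk}E-h^0(E)$. Apply (C1). ∎

*Proof of Theorem D.* The function $(L,s)\mapsto\chi_c(U_s\cap L,E)$ is the stalk Euler characteristic of an object on the product of a Grassmannian with $S$. So it is constructible, and so is its generic value on each fibre over $S$.

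We prove the other assertions by induction on $d$, starting with $d=-1$ and $U=\emptyset$. Semicontinuity of a constructible function can be tested on curves. So can being lisse, by Lemma 2.1. We may therefore assume that $S=C$ is a smooth connected curve and that $\boldsymbol\chi$ is constant outside one point $c$. For $t\ne c$, we must show that $\boldsymbol\chi(c)\le\boldsymbol\chi(t)$, and that equality implies that $f_!E$ is lisse at $c$.

Write $P=\mathbb P^n$, and let $q:P\times C\to C$ be the projection. Let $M$ be the extension by zero of $E[d+1]$ to $P\times C$. It is a module because the immersion is affine. Put $G=q_+M=f_!E[d+1]$.

*Step 1: hyperplane sections.* Consider the pairs $(H,s)\in P'\times C$ such that $U_s\cap H$ is smooth of pure dimension $d-1$, possibly empty, and has invariant $(\chi_d(s),\dots,\chi_1(s))$. They form a constructible set that is dense in every closed fibre over $C$. Its complement has dimension at most $n$ and is not dense in $P'\times\{c\}$. The closure of the complement therefore does not contain $P'\times\{c\}$. So our set contains an open neighbourhood $\Omega$ of some point $(H,c)$.

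The sections $U_s\cap H$ form a smooth family of relative dimension $d-1$ over $\Omega$, with an affine immersion into $P\times\Omega$. By induction,
$$(\chi_d(c),\dots,\chi_1(c))\le(\chi_d(t),\dots,\chi_1(t)).$$
If the inequality is strict, we are done. Otherwise the invariant of this family is constant on $\Omega$. By induction, the relative Radon transform $(\pi'\times\mathrm{id})_+(\pi\times\mathrm{id})^+M$ is then lisse on $\Omega$.

*Step 2: weak Lefschetz.* Let $i:H\times C\to P\times C$ be the inclusion and $j$ its complement. By base change, $q_+i_+i^+M$ and $q_+i_+i^!M$ are, up to shift, the ordinary and extraordinary restrictions of the Radon transform to $\{H\}\times C$. Both are therefore lisse at $c$.

Consider the exact sequences
$$H^a(q_+j_!j^+M)\to H^aG\to H^a(q_+i_+i^+M),$$
$$H^a(q_+i_+i^!M)\to H^aG\to H^a(q_+j_+j^+M).$$
Since $qj$ is affine, the first term of the first sequence vanishes for $a<0$, and the last term of the second vanishes for $a>0$. Subquotients of lisse modules are lisse by Proposition 4.1(a). Hence $H^aG$ is lisse at $c$ for all $a\ne0$. It follows that
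$$\chi_0(t)-\chi_0(c)=e_c(G)=e_c(H^0G).$$
By Lemma 8.1, this is nonnegative, and it vanishes only if $G$ is lisse at $c$. ∎

*Proof of Corollary E.* The subscheme $Z$ is a relative Cartier divisor, so $j$ is affine and Theorem D applies locally on $S$. Here $\chi_1$ is $r$ times the degree of the fibre, which is locally constant. By the Grothendieck–Ogg–Shafarevich formula,
$$\chi_0(s)=\delta(s)-r\chi(X_s),$$
and $\chi(X_s)$ is locally constant. So $\delta$ is lower semicontinuous, and if it is locally constant then $f_!E$ is lisse. Conversely, if $f_!E$ is lisse, then $\chi_0$ is locally constant, and hence so is $\delta$.

Now let $S$ be smooth. If $j_!E$ is ULA, then $f_!E$ is lisse by (U2) and Lemma 5.1.

Suppose conversely that $f_!E$ is lisse. After any base change, let $i$ be a closed immersion into the base and let $G$ satisfy $i^!G=0$. Use the same letters for their pullbacks to $X$. By (U5), the object $i^!(j_!E\otimes G)$ vanishes on $U$, so it is supported on $Z$. Its direct image is $i^!(f_!E\otimes G)$, which vanishes by (U5). Direct image under a finite morphism is conservative, so the object is zero. ∎
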